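\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\dH{\dim_{\mathcal H}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\epsilon}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cD{\mathcal D}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The $\frac{d+1}{2}$ barrier for dot products in thin subsets of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the dot product analogue of the Falconer distance conjecture is false in every dimension $d\geq 2$. For odd $d$ we construct a compact set $E\subset\R^d$ of Hausdorff dimension $\frac{d+1}{2}$ such that
$$E\cdot E=\{x\cdot y:x,y\in E\}$$
has Lebesgue measure zero, so the classical threshold $\frac{d+1}{2}$ is sharp. For even $d$ we construct such a set of dimension $\frac d2+\frac14$, and we prove that $|E\cdot E|>0$ whenever $\dH(E)>\frac{d+1}{2}-\kappa$, where $\kappa>0$ is an absolute constant. Thus $\frac{d+1}{2}$ can be lowered if and only if $d$ is even.

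We also show that the sharp threshold for pinned dot products is $\frac{d+1}{2}$ in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Falconer distance problem}
Falconer \cite{Fal85} proved that the distances determined by a compact set $E\subset\R^d$, $d\geq2$, have positive Lebesgue measure once $\dH(E)>\frac{d+1}{2}$. Lattice examples suggested that $\frac d2$ should be enough. Wolff \cite{Wol99} and Erdo\u{g}an \cite{Erd05} reached $\frac d2+\frac13$, and Guth, Iosevich, Ou and Wang \cite{GIOW} reached $\frac54$ in the plane. A proof of the conjecture in all dimensions was released by OpenAI \cite{OAI} in September 2026; see also \cite{BIY,ILLLR}. We do not use these results.

\subsection{Dot products and the $\frac{d+1}{2}$ barrier}
Falconer's exponent $\frac{d+1}{2}$ is known to suffice for many other configurations. In his paper on $2$-chains, Liu \cite{Liu} lists several of them, starting with dot products. He records $\frac d2$ as the expected threshold, and proposes getting below $\frac{d+1}{2}$ as a first goal, which he achieves for $2$-chains.

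This paper is about dot products. Write $E\cdot F=\{x\cdot y:x\in E,\ y\in F\}$ and
$$\alpha_d=\inf\{s:\ |E\cdot E|>0\text{ for every compact }E\subset\R^d\text{ with }\dH(E)>s\}.$$
Lattices give $\alpha_d\geq\frac d2$. In the other direction $\alpha_d\leq\frac{d+1}{2}$, see \cite{EHI,EIT,PS00}. More precisely, Falconer's argument gives, for $0<\beta\leq1$,
\begin{equation}\label{classical}
\dH(E)>\frac{d-1}{2}+\beta\quad\Longrightarrow\quad\cH^\beta(E\cdot E)>0.
\end{equation}
We recall the proof in Section 3. Iosevich and Senger \cite{IS} showed that, below $\frac{d+1}{2}$, the natural measure on $E\cdot E$ can have unbounded density. This limits one method but does not make $E\cdot E$ small. We know of no earlier improvement of either bound on $\alpha_d$.

\subsection{Odd and even dimensions}
It turns out that $\frac d2$ is never the threshold, and that the answer depends on the parity of $d$. In odd dimensions \eqref{classical} is optimal for every $\beta$.

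\begin{theorem}\label{odd}
Let $d\geq3$ be odd and $0<\beta\leq1$. There is a compact set $E\subset\R^d$ with
$$\dH(E)=\frac{d-1}{2}+\beta\qquad\text{and}\qquad\cH^\beta(E\cdot E)=0.$$
In particular $\alpha_d=\frac{d+1}{2}$.
\end{theorem}

In even dimensions both classical bounds can be improved.

\begin{theorem}\label{even}
There is an absolute constant $\kappa>0$ such that the following hold for every even $d\geq2$.
\begin{enumerate}
\item[(i)] There is a compact set $E\subset\R^d$ with $\dH(E)\geq\frac d2+\frac14$ and $|E\cdot E|=0$.
\item[(ii)] If $E,F\subset\R^d$ are compact and both have Hausdorff dimension greater than $\frac{d+1}{2}-\kappa$, then $|E\cdot F|>0$.
\end{enumerate}
In particular $\frac d2+\frac14\leq\alpha_d\leq\frac{d+1}{2}-\kappa$.
\end{theorem}

We do not determine $\alpha_d$ for even $d$, and our $\kappa$ is not explicit. Over finite fields a dependence on parity is familiar from the work of Hart, Iosevich, Koh and Rudnev \cite{HIKR}. There it comes from isotropic subspaces, which the Euclidean dot product does not have.

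\subsection{Pinned dot products}
If $\dH(E)>\frac{d+1}{2}$, then $|E\cdot y|>0$ for some $y\in E$. Indeed, the directions of the points of $E$ form a set of dimension at least $\dH(E)-1$, while the directions in which $E$ has a null projection form a set of dimension at most $d-\dH(E)$ \cite{Fal82}. See \cite{BMS} for related estimates. Here the threshold is sharp for both parities.

\begin{theorem}\label{pinned}
For every $d\geq2$ there is a compact set $E\subset\R^d$ with $\dH(E)=\frac{d+1}{2}$ such that $|E\cdot y|=0$ for every $y\in E$.
\end{theorem}

So in even dimensions the pinned and unpinned thresholds are different.

\subsection{An oscillatory estimate on fractal sets}
We reduce Theorem \ref{even}(ii) to the plane by slicing and projecting. In the plane, the Mellin transform in the radial variable leads to the following estimate.

\begin{theorem}\label{osc}
There is $\kappa_0>0$ with the following property. Let $|\lambda|\geq1/\kappa_0$, and let $U$ and $V$ be probability measures on $[2,3)$ and $[0,1)$ such that
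$$U(B(x,r)),\ V(B(x,r))\leq|\lambda|^{\kappa_0}r^{1/2}\qquad\text{for all }x\in\R,\ r\geq|\lambda|^{-1}.$$
Then for all Borel functions $f,g$ with $|f|,|g|\leq1$,
$$\left|\iint f(u)\,g(v)\,e^{i\lambda\log(u-v)}\,dU(u)\,dV(v)\right|\leq|\lambda|^{-\kappa_0}.$$
\end{theorem}

This is the kernel of the fractal uncertainty principle of Dyatlov and Zahl \cite{DZ}. For Ahlfors regular measures, power savings of this kind were proved by Dyatlov and Jin \cite{DJ}. Bourgain and Dyatlov \cite{BD} brought sum-product estimates to bear on the problem, for limit sets of Fuchsian groups. We need measures that satisfy only an upper bound. Our proof uses the Furstenberg set estimate of Ren and Wang \cite{RW}.

\medskip
{\bf Notations.} We write $X\lesssim Y$ for $X\leq CY$, and $\|\mu\|$ for total mass. Measures are nonnegative and compactly supported, and $\widehat\mu(\xi)=\int e^{-ix\cdot\xi}d\mu(x)$. A measure is \emph{$s$-Frostman} if $\mu(B(x,r))\lesssim r^s$ for all $x$ and $r$. The orthogonal projection onto a subspace $W$ is $P_W$, and subspaces are always linear. We often use the standard bound (compare \cite[Lemma 3.1]{Liu})
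\begin{equation}\label{ball}
\int_{|\xi|\leq R}|\widehat\mu(\xi)|^2\,d\xi\lesssim R^d\,\|\mu\|\,\sup_x\mu(B(x,1/R)).
\end{equation}

\medskip
{\bf Organization.} Section 2 contains the constructions. Section 3 contains a Fourier lemma, which gives \eqref{classical}, and a slicing lemma. In Section 4 we prove Theorem \ref{osc} and deduce Theorem \ref{even}(ii).

\section{Proof of Theorem \ref{odd}, Theorem \ref{even}(i) and Theorem \ref{pinned}}

\subsection{Idea of the proof}
For two different sets in odd dimensions there is an easy example, in the spirit of Lenz's construction with orthogonal circles \cite{Erd60}. Split $\R^d$ orthogonally as $\R p\oplus L\oplus L'$, with $|p|=1$ and $\dim L=\dim L'=\frac{d-1}{2}$. Take a set $G\subset\R$ of dimension $1$ with $|G\cdot G|=0$, built from geometric progressions. Then $Gp+L$ and $Gp+L'$ have dimension $\frac{d+1}{2}$, and their dot products lie in $G\cdot G$. In even dimensions we replace $G$ by a planar example of dimension $\frac54$. It resembles the train tracks of Katz and Tao \cite{KT}, with radial tracks and with slats in geometric progression.

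A single set has to be tested against itself. As in the avoidance constructions of Keleti \cite{Kel}, M\'ath\'e \cite{Mathe} and Fraser and Pramanik \cite{FP}, we treat pairs of pieces one after another, at smaller and smaller scales. The order of the steps matters. One piece is flattened onto a subspace $W$, and it stays in $W$ while all the pieces on the other side are treated. This is possible because every point of $\R^d$ lies in a subspace that contains $W^\perp$ and has the same dimension as $W$.

We handle the three theorems together. For compact sets $K,K'$ define a size $S(K,K')$, and parameters $m$ and $s_0$, by
$$\begin{array}{llll}
\text{(I)}& m=1,& s_0=\beta,& S(K,K')=\cH^\beta_\infty(K\cdot K');\\[2pt]
\text{(II)}& m=2,& s_0=\frac54,& S(K,K')=|K\cdot K'|;\\[2pt]
\text{(III)}& m=2,& s_0=\frac32,& S(K,K')=\sup_{y\in K'}|K\cdot y|.
\end{array}$$
Here $\cH^\beta_\infty$ is Hausdorff content. Case (I) is for odd $d$, and cases (II) and (III) are for even $d$. Put
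$$d=2\ell+m,\qquad k=\ell+m,\qquad s=\ell+s_0.$$
Then $s$ equals $\frac{d-1}{2}+\beta$, $\frac d2+\frac14$ and $\frac{d+1}{2}$ in the three cases, and $s\leq k$.

In each case $S$ is monotone and subadditive in each variable. By compactness it is also \emph{stable}: a strict inequality $S(K,K')<\e$ remains true for small closed neighborhoods of $K$ and $K'$.

\subsection{The model cases in $\R$ and $\R^2$}

\begin{lemma}\label{model}
Let $0<\tau<s_0$. There are proper subspaces $Z,Z'\subset\R^m$ and bounded functions $w_n\geq0$ on $\R^m\setminus Z$ and $w_n'\geq0$ on $\R^m\setminus Z'$ with the following properties. For all compact $K\subset\R^m\setminus Z$ and $K'\subset\R^m\setminus Z'$,
\begin{enumerate}
\item[(a)] $\int\phi\,w_n\to\int\phi$ for continuous $\phi$ supported in $K$;
\item[(b)] the measures $1_Kw_n\,dx$ are $\tau$-Frostman, uniformly in $n$;
\item[(c)] $S(K\cap\supp w_n,\ K'\cap\supp w_n')\to0$.
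\end{enumerate}
Properties (a) and (b) also hold for $w_n'$ and $K'$.
\end{lemma}

\begin{proof}
For a periodic set $A$, let $\langle A\rangle$ be the multiple of $1_A$ with mean $1$. In suitable local coordinates, each of our weights is constant on a union of cubes of side $\delta=\delta(n)$ and zero elsewhere. So it is enough to check (b) for radii $\delta\leq r\leq1$.

\smallskip
\emph{Case (I).} Let $\delta=1/n$, $M=\lfloor n^\tau\rfloor$, $A=M^{-1}\Z+[0,\delta]$, and
$$w_n(x)=w_n'(x)=\langle A\rangle(\log|x|),\qquad Z=Z'=\{0\}.$$
The period of $A$ tends to $0$, which gives (a). An interval of length $r$ has mass $\lesssim r+M^{-1}\lesssim r^\tau$. For $x,y$ in the supports we have $\log|xy|\in M^{-1}\Z+[0,2\delta]$. So the size in (c) is $\lesssim M\delta^\beta\to0$.

\smallskip
In the planar cases we use the coordinates $u=x_2/x_1$ and $v=-y_1/y_2$, in which
\begin{equation}\label{factor}
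x\cdot y=x_1y_2\,(u-v).
\end{equation}
We take $Z=\{x_1=0\}$ and $Z'=\{y_2=0\}$, and fix $0<\eta<\min(s_0-\tau,1)$.

\smallskip
\emph{Case (II).} Let $\delta=n^{-8}$, $M=\lfloor n^{6-\eta}\rfloor$, and
$$A=\frac{\Z}{M}+[0,\delta],\qquad B=\frac{\Z}{n}+\left\{\frac{i}{nM}:i\in\Z,\ 0\leq i\leq Mn^{-3}\right\}+[0,\delta].$$
Thus $B$ consists of clusters of length about $n^{-4}=\delta^{1/2}$, placed at the multiples of $1/n$. Define
$$w_n(x)=\langle A\rangle(\log|x_1|)\,\langle B\rangle(u),\qquad w_n'(y)=\langle A\rangle(\log|y_2|)\,\langle B\rangle(v).$$
Both periods tend to $0$, which gives (a). If $r\geq n^{-4}$, a ball of radius $r$ has mass $\lesssim r(r+n^{-1})\lesssim r^{5/4}$. If $n^{-8}\leq r\leq n^{-4}$, its mass is
$$\lesssim\Big(r+\frac1M\Big)\Big(\frac{n^2}{M}+rn^3\Big)\lesssim n^{2\eta}\big(rn^{-4}+r^2n^3+n^{-10}+rn^{-3}\big)\lesssim r^{5/4-\eta}.$$
This gives (b).

For (c), fix $\theta>0$. By \eqref{factor}, the pairs with $|u-v|<\theta$ have their dot products in an interval of length $O(\theta)$. For the other pairs, when $n$ is large,
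$$u-v=\frac jn+\frac{i}{nM}+O(\delta),\qquad\frac{\theta n}{2}\leq|j|\lesssim n,\qquad|i|\leq Mn^{-3},$$
with integers $i,j$. Since $|i/(jM)|\lesssim_\theta\delta^{1/2}$, Taylor's formula gives
$$\log|u-v|=\log\frac{|j|}{n}+\frac{i}{jM}+O_\theta(\delta).$$
Also $\log|x_1y_2|\in M^{-1}\Z+O(\delta)$, and $M^{-1}\Z\subset(jM)^{-1}\Z$. Hence
$$\log|x\cdot y|\in\log\frac{|j|}{n}+\frac{\Z}{jM}+O_\theta(\delta).$$
These logarithms lie in a bounded interval depending on $\theta$. There are $O(n)$ values of $j$, so they fill a set of measure $\lesssim_\theta n\cdot nM\cdot\delta\leq n^{-\eta}$. Let $n\to\infty$ and then $\theta\to0$.

\smallskip
\emph{Case (III).} This is the classical lattice example for exceptional projections \cite{KM}. Let $\delta=n^{-4}$ and $M=\lfloor n^{3-\eta}\rfloor$, let $\mathcal F_n$ be the set of rationals with denominator at most $n$, and put
$$w_n=\langle M^{-1}\Z^2+[0,\delta]^2\rangle,\qquad w_n'(y)=\langle\mathcal F_n+[0,\delta]\rangle(v).$$
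Farey fractions are equidistributed, which gives (a). They are $n^{-2}$-separated, and about $n^2$ of them lie in a unit interval. So a ball of radius $r\geq\delta$ has $w_n'$-mass $\lesssim r(r+n^{-2})\lesssim r^{3/2}$. Its $w_n$-mass is $\lesssim r^2+M^{-2}\lesssim r^{3/2-\eta}$.

Finally, fix $y$ with $v=i/j+O(\delta)$ and $1\leq j\leq n$. Then
$$x\cdot y=y_2(x_2-vx_1)\in y_2\big((jM)^{-1}\Z+O(\delta)\big).$$
So the size in (c) is $\lesssim nM\delta\leq n^{-\eta}$.
\end{proof}

\subsection{Perturbations of measures}
For $0<t<d$ put
$$\|\mu\|_t^2=\int|\widehat\mu(\xi)|^2(1+|\xi|)^{t-d}\,d\xi,$$
and let $\cM_t$ be the set of measures with $\|\mu\|_t<\infty$. These norms increase with $t$. The support of a nonzero $\mu\in\cM_t$ has dimension at least $t$ \cite{Mat15}.

We call $\mu'\in\cM_t$ an \emph{$\e$-perturbation} of $\mu\in\cM_t$ if $\|\mu'-\mu\|_t<\e$ and $\supp\mu'$ lies in the $\e$-neighborhood of $\supp\mu$. When we perturb repeatedly, or perturb the terms of a sum, the errors add. ``Perturb'' will mean ``replace by an $\e$-perturbation, with $\e$ as small as we wish''.

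\begin{lemma}\label{weak}
Let $t<t'$. Suppose that $\mu_n\to\mu$ weakly, that $\supp\mu_n\subset\supp\mu$, and that the $\mu_n$ are uniformly $t'$-Frostman. Then $\|\mu_n-\mu\|_t\to0$.
\end{lemma}

\begin{proof}
The limit $\mu$ is also $t'$-Frostman. By \eqref{ball}, the region $|\xi|>R$ contributes $O(R^{t-t'})$ to $\|\mu_n-\mu\|_t^2$, uniformly in $n$. On $|\xi|\leq R$ use bounded convergence.
\end{proof}

\begin{lemma}\label{approx}
Let $t<k$ and $\mu\in\cM_t$.
\begin{enumerate}
\item[(a)] Suppose $\mu$ is supported on a subspace $W$ with $\dim W\geq k$, and let $Z$ be a proper subspace of $W$. Then $\mu$ can be perturbed to a measure on $W$ with a smooth density that vanishes near $Z$.
\item[(b)] Let $L$ be a subspace with $\dim L<k$. Then $\mu$ can be perturbed to a finite sum of measures in $\cM_t$, each supported on a $k$-dimensional subspace containing $L$.
\end{enumerate}
\end{lemma}

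\begin{proof}
(a) Convolve $\mu$ with a smooth approximate identity on $W$. This converges in $\|\cdot\|_t$ by dominated convergence. Then multiply by smooth cutoffs that vanish near $Z$ and increase to $1$ off $Z$, and apply Lemma \ref{weak} with $t'=k$.

(b) We may assume $k<d$ and, after enlarging $L$, that $\dim L=k-1$. Use orthogonal coordinates $(x',r,x'')\in L\times\R\times\R^{d-k}$. By (a) with $W=\R^d$, we may assume that $\mu$ has a smooth density $f$ vanishing near $\{r=0\}$. For $z\in\R^{d-k}$, let $\mu_z$ be the image of
$$f(x',r,rz)\,|r|^{d-k}\,dx'\,dr$$
under $(x',r)\mapsto(x',r,rz)$. It is supported on the $k$-dimensional subspace $L+\R(0,1,z)$, and $\mu=\int\mu_z\,dz$. The measures $\mu_z$ vanish for large $|z|$, depend weakly continuously on $z$, and are uniformly $k$-Frostman. So Lemma \ref{weak} applies to Riemann sums of this integral.
\end{proof}

The next statement is the main step. It applies to arbitrary pairs of measures.

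\begin{proposition}\label{two}
Let $0<t<s$, let $\mu,\nu\in\cM_t$, and let $\e>0$. There are $\e$-perturbations $\mu'$ of $\mu$ and $\nu'$ of $\nu$ with
$$S(\supp\mu',\supp\nu')<\e.$$
\end{proposition}

\begin{proof}
\emph{Step 1.} Suppose that $\mu$ and $\nu$ are supported on $k$-dimensional subspaces $W$ and $W'$, with $W'\supset W^\perp$. We show that the conclusion holds with $\mu'$ still supported on $W$.

Since $\dim W^\perp=\ell$, the subspace $\Pi=W\cap W'$ has dimension $m$, and $W'=\Pi\oplus W^\perp$. Therefore
\begin{equation}\label{lenz}
x\cdot y=P_\Pi x\cdot P_\Pi y\qquad\text{for all }x\in W,\ y\in W'.
\end{equation}
Identify $\Pi$ isometrically with $\R^m$, and apply Lemma \ref{model} with $0<\tau<s_0$ and $\ell+\tau>t$. By Lemma \ref{approx}(a), we may assume that $\mu$ and $\nu$ have smooth densities on $W$ and $W'$, and that the projections of their supports to $\Pi$ avoid $Z$ and $Z'$ respectively. Put
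$$d\mu_n(x)=w_n(P_\Pi x)\,d\mu(x),\qquad d\nu_n(y)=w_n'(P_\Pi y)\,d\nu(y).$$
The fibers of $P_\Pi$ in $W$ and in $W'$ have dimension $\ell$. So these measures are uniformly $(\ell+\tau)$-Frostman, and they converge weakly to $\mu$ and $\nu$. By Lemma \ref{weak} they are $\e$-perturbations for large $n$. By \eqref{lenz} and Lemma \ref{model}(c), $S(\supp\mu_n,\supp\nu_n)\to0$.

\smallskip
\emph{Step 2.} Suppose that $\mu$ is supported on a $k$-dimensional subspace $W$, and that $\nu$ is arbitrary. By Lemma \ref{approx}(b) with $L=W^\perp$, perturb $\nu$ to $\nu_1+\dots+\nu_N$, where each $\nu_j$ is supported on a $k$-dimensional subspace containing $W^\perp$.

For $j=1,\dots,N$ in turn, apply Step 1 to the current $\mu$ and to $\nu_j$, making their size less than $\e/N$. This is allowed because $\mu$ remains supported on $W$ throughout. By stability, each perturbation can be taken so small that the earlier inequalities persist. Subadditivity gives the conclusion.

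\smallskip
\emph{Step 3.} In general, use Lemma \ref{approx}(b) with $L=\{0\}$ to perturb $\mu$ to $\mu_1+\dots+\mu_N$, where each $\mu_i$ is supported on a $k$-dimensional subspace. For $i=1,\dots,N$ in turn, apply Step 2 to $\mu_i$ and the current $\nu$, making their size less than $\e/N$. Each $\mu_i$ is left untouched until its turn. Stability and subadditivity finish the proof.
\end{proof}

\subsection{Construction of the set}
In cases (II) and (III) put $\beta=1$. Consider the following countably many quantities attached to a compact set $K$:
\begin{itemize}
\item $S(K\cap Q,K\cap Q')$, for each ordered pair of disjoint closed dyadic cubes $Q,Q'$;
\item $\cH^\beta_\infty(\{|x|^2:x\in K\})$.
\end{itemize}
List them as $T_1,T_2,\dots$, with each one appearing infinitely often. By compactness, a strict upper bound for $T_i(K)$ persists for a small neighborhood of $K$.

Fix $0<t_1<t_2<\cdots$ with $t_i\to s$. Let $\mu_0\neq0$ be a measure with a smooth density, supported away from the origin. We construct measures $\mu_i$ with smooth densities such that $\mu_i$ is an $\e_i$-perturbation of $\mu_{i-1}$ in $\cM_{t_i}$ and
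\begin{equation}\label{task}
T_i(\supp\mu_i)<1/i.
\end{equation}
At each stage $\e_i$ may be as small as we wish.

Suppose first that $T_i$ corresponds to a pair $Q,Q'$. Take smooth cutoffs $0\leq\chi,\chi'\leq1$ with disjoint supports, equal to $1$ near $Q$ and near $Q'$ respectively. Apply Proposition \ref{two} to $\chi\mu_{i-1}$ and $\chi'\mu_{i-1}$, and leave $(1-\chi-\chi')\mu_{i-1}$ unchanged. If the perturbations are small, only the first piece meets $Q$ and only the second meets $Q'$. This gives \eqref{task}.

Suppose next that $T_i$ is the last quantity. Multiply $\mu_{i-1}$ by $w_n(|x|)$, where $w_n$ is the weight of case (I), with $\tau<\beta$ and $d-1+\tau>t_i$. Such a $\tau$ exists because $s\leq d-1+\beta$. The resulting measures are uniformly $(d-1+\tau)$-Frostman and converge weakly to $\mu_{i-1}$. Lemmas \ref{weak} and \ref{model}(c) give \eqref{task} for large $n$.

In both cases we finish the stage with a small mollification.

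Choose the $\e_i$ to decrease so quickly that
\begin{itemize}
\item all the supports stay in a fixed compact set that avoids the origin;
\item $\sum_i\e_i<\|\mu_0\|_{t_1}$;
\item \eqref{task} holds for the closed $\big(\sum_{j>i}\e_j\big)$-neighborhood of $\supp\mu_i$, for each $i$.
\end{itemize}
Then $\mu_i$ converges in $\|\cdot\|_t$, for every $t<s$, to a nonzero measure $\mu$. Its support $E$ has $\dH(E)\geq s$, and $T_i(E)<1/i$ for all $i$. So every quantity in the list vanishes for $E$.

Any two distinct points lie in disjoint closed dyadic cubes. In cases (I) and (II), $E\cdot E$ is therefore a countable union of $\cH^\beta$-null sets. In case (III) the same holds for $E\cdot y$, for every $y\in E$.

This proves Theorem \ref{even}(i), and also Theorem \ref{odd}, where equality of dimensions follows from \eqref{classical}. Theorem \ref{pinned} is case (III) for even $d$, and case (I) with $\beta=1$ for odd $d$. There, equality of dimensions follows from the discussion in Section 1.4. \qed

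\section{Fourier and slicing lemmas}
The first lemma is a version of the classical argument of \cite{Fal85,EIT}.

\begin{lemma}\label{L1}
Let $\phi$ be a smooth real function near $(u_0,v_0)\in\R^{d-1}\times\R^{d-1}$, with $\det\partial_u\partial_v\phi(u_0,v_0)\neq0$. Let $\mu,\mu'$ be $s$-Frostman measures on $\R\times\R^{d-1}$, whose projections to $\R^{d-1}$ are supported sufficiently close to $u_0$ and $v_0$ respectively. Let $\nu$ be the image of $\mu\times\mu'$ under
$$((p,u),(q,v))\mapsto p+q+\phi(u,v).$$
Then for $R\geq1$,
$$\int_{R\leq|\lambda|\leq2R}|\widehat\nu(\lambda)|\,d\lambda\lesssim R^{\frac{d+1}{2}-s}.$$
\end{lemma}

\begin{proof}
Let $A_\lambda$ and $B_\lambda$ be the projections of $e^{-i\lambda p}\mu$ and $e^{-i\lambda q}\mu'$ to $\R^{d-1}$. Then $\widehat{A_\lambda}(\xi)=\widehat\mu(\lambda,\xi)$, similarly for $B_\lambda$, and
$$\widehat\nu(\lambda)=\iint\chi(u,v)\,e^{-i\lambda\phi(u,v)}\,dA_\lambda(u)\,dB_\lambda(v),$$
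where $\chi$ is a smooth cutoff near $(u_0,v_0)$. By integration by parts, the Fourier transform of $\chi e^{-i\lambda\phi}$ is $O_N(|\zeta|^{-N})$ for $|\zeta|\geq CR$. So we may truncate $A_\lambda$ and $B_\lambda$ to frequencies $|\xi|\leq CR$, with an error $O_N(R^{-N})$.

By H\"ormander's theorem \cite{Hor}, the operator with kernel $\chi e^{-i\lambda\phi}$ has norm $\lesssim R^{-\frac{d-1}{2}}$ on $L^2(\R^{d-1})$. Hence
$$|\widehat\nu(\lambda)|\lesssim R^{-\frac{d-1}{2}}\int_{|\xi|\leq CR}\Big(|\widehat\mu(\lambda,\xi)|^2+|\widehat{\mu'}(\lambda,\xi)|^2\Big)\,d\xi+R^{-N}.$$
Integrate in $\lambda$ and apply \eqref{ball}.
\end{proof}

\begin{proof}[Proof of \eqref{classical}]
Take an $s$-Frostman measure on $E$ with $s>\frac{d-1}{2}+\beta$, and restrict it to a small neighborhood of a nonzero point of its support. After a rotation, we may write $x=e^p(1,u)$ and $y=e^q(1,v)$ with $u,v$ near $0$. Then
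$$\log(x\cdot y)=p+q+\log(1+u\cdot v).$$
By Lemma \ref{L1}, the image measure $\nu$ satisfies $\int_{|\lambda|\leq R}|\widehat\nu|\lesssim R^{1-\beta}$. So for every short interval $I$,
$$\nu(I)\lesssim|I|\int_{|\lambda|\leq1/|I|}|\widehat\nu|\lesssim|I|^\beta.$$
The mass distribution principle gives \eqref{classical}.
\end{proof}

The second lemma is a variant of the Marstrand--Mattila slicing theorem \cite{Mat95}, for hyperplanes through the origin.

\begin{lemma}\label{slice}
Let $A\subset\R^n$ be compact with $\dH(A)>a>2$. Then $\dH(A\cap\omega^\perp)>a-1$ for a set of $\omega\in S^{n-1}$ of positive measure.
\end{lemma}

\begin{proof}
Take an $a'$-Frostman probability measure $\mu$ on $A$, supported away from $0$, with $a'>a$. Fix $t$ with $a-1<t<a'-1$. Let $\mu_{\omega,\e}$ be $\e^{-1}$ times the restriction of $\mu$ to $\{|x\cdot\omega|\leq\e\}$. Then $\int\|\mu_{\omega,\e}\|\,d\omega\gtrsim1$.

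The set of $\omega$ with $|x\cdot\omega|\leq\e$ and $|y\cdot\omega|\leq\e$ has measure $\lesssim\e^2/|x\wedge y|$. For fixed $x$ and $b\lesssim r$, the set $\{y:|x-y|\leq r,\ |x\wedge y|\leq b\}$ is covered by $O(r/b)$ balls of radius $b$. So the $t$-energies $I_t$ satisfy
$$\int I_t(\mu_{\omega,\e})\,d\omega\lesssim\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|^t\,|x\wedge y|}\lesssim\sum_{r\lesssim1}\ \sum_{b\lesssim r}r^{1-t}b^{a'-2}\lesssim1,$$
where $r$ and $b$ are dyadic. The last step uses $a'>2$ and $t<a'-1$.

Since $\|\mu_{\omega,\e}\|^2\lesssim I_t(\mu_{\omega,\e})$, the Paley--Zygmund and Markov inequalities give constants $c,C>0$ such that
$$\{\omega:\ \|\mu_{\omega,\e}\|\geq c,\ I_t(\mu_{\omega,\e})\leq C\}$$
has measure at least $c$ for every small $\e$. So a set of $\omega$ of positive measure belongs to infinitely many of these sets as $\e=1/j\to0$. For such $\omega$, a weak limit is a nonzero measure on $A\cap\omega^\perp$ with finite $t$-energy.
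\end{proof}

\section{Proof of Theorem \ref{osc} and Theorem \ref{even}(ii)}

\subsection{Proof of Theorem \ref{osc}}
Write $|P|_\rho$ for the $\rho$-covering number of $P$. A nonempty bounded set $P$ is a \emph{$(\rho,t,C)$-set} if
$$|P\cap B(x,r)|_\rho\leq Cr^t|P|_\rho\qquad\text{for all }x\text{ and all }\rho\leq r\leq1.$$
We use the following case of \cite[Theorem 4.1]{RW}. Any exponent greater than $\frac12$ in place of $\frac34$ would do, and that much goes back to Bourgain's sum-product and projection theorems \cite{Bou}.

\begin{theorem}[Ren--Wang]\label{RW}
For every $\e>0$ there is $\eta>0$ such that the following holds for small $\rho$. Let $P$ be a $(\rho,1,\rho^{-\eta})$-set in a fixed bounded part of $\R^2$. For each $z\in P$, let $\mathcal L(z)$ be a family of lines passing within $O(\rho)$ of $z$, whose directions form a $(\rho,\frac12,\rho^{-\eta})$-set with $\rho$-covering number comparable to $N$. Then $\bigcup_z\mathcal L(z)$ has $\rho$-covering number $\gtrsim\rho^{-\frac34+\e}N$ in the space of lines.
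\end{theorem}

Suppose that Theorem \ref{osc} fails. Then there is a sequence of examples with $\delta=|\lambda|^{-1}\to0$ such that
\begin{equation}\label{frost}
U(B(x,r)),\ V(B(x,r))\leq\delta^{-o(1)}r^{1/2}\qquad(r\geq\delta),
\end{equation}
and such that the oscillatory integral has modulus at least $\delta^{o(1)}$. All $o(1)$ terms refer to this sequence.

\smallskip
\emph{Step 1: uniform pieces.} For $0\leq j\leq1$, let $\cD_j$ be the family of dyadic intervals with length in $(\delta^j/2,\delta^j]$. Discard the intervals of $\cD_1$ with $U$-mass less than $\delta^2$; their total mass is $O(\delta)$. Let $L=\lceil\sqrt{\log(1/\delta)}\rceil$. Sort the remaining points $u$ according to the dyadic sizes of the $U$-masses of the intervals of $\cD_0,\cD_{1/L},\dots,\cD_1$ that contain $u$. There are $\delta^{-o(1)}$ classes. Do the same for $V$.

For some classes $X$ and $Y$, the integral over $X\times Y$ still has modulus at least $\delta^{o(1)}$. In particular $U(X),V(Y)\geq\delta^{o(1)}$. So at each of the chosen scales, the intervals meeting $X$ have comparable masses, and their number is the reciprocal of this mass up to a factor $\delta^{o(1)}$. From scale $j$ to scale $j'>j$, this number grows by a factor at most $O(\delta^{-(j'-j)})$. The same holds for $Y$.

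By the Arzel\`a--Ascoli theorem, along a subsequence there are nondecreasing $1$-Lipschitz functions $F,G$ on $[0,1]$ such that, uniformly in $j$,
\begin{equation}\label{profile}
U(I)=\delta^{F(j)+o(1)},\qquad V(J)=\delta^{G(j)+o(1)}
\end{equation}
for all $I\in\cD_j$ meeting $X$ and all $J\in\cD_j$ meeting $Y$. We have $F(0)=G(0)=0$, and \eqref{frost} gives $F(j),G(j)\geq j/2$. For such intervals put
$$U_I=\frac{U|_{I\cap X}}{U(I)},\qquad V_J=\frac{V|_{J\cap Y}}{V(J)}.$$
These measures have mass at most $1$.

\smallskip
\emph{Step 2: linearization.} Call $(a,b,h)$ \emph{admissible} if $a+b+h=1$ and $0<h<\min(a,b)$. Fix an admissible triple and put
$$\rho=\delta^h,\qquad\sigma=\frac{F(a+h)-F(a)}{h},\qquad\sigma'=\frac{G(b+h)-G(b)}{h}.$$
Below, $I$ ranges over the intervals of $\cD_a$ meeting $X$, and $J$ over the intervals of $\cD_b$ meeting $Y$. Let
$$\mathfrak m=\sum_JV(J)\,V_J\times V_J.$$
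This is a measure on pairs $(v,v')$, and its first marginal is at most $V$. Split the integral over the rectangles $I\times J$ and apply the Cauchy--Schwarz inequality in $(I,J,u)$. This gives
\begin{equation}\label{CS}
\sum_IU(I)\int\left|\int e^{i\lambda(\log(u-v)-\log(u-v'))}\,dU_I(u)\right|d\mathfrak m(v,v')\geq\delta^{o(1)}.
\end{equation}

Let $u_I$ be the left endpoint of $I$, and put
$$y=\frac{v-v'}{\delta^b}\in[-1,1],\qquad w=\frac{y}{(u_I-v)^2}\in[-1,1].$$
The $u$-derivative of $\log(u-v)-\log(u-v')$ is $\frac{v-v'}{(u-v)(u-v')}$. So for $u\in I$, the phase in \eqref{CS} equals a term independent of $u$ plus
$$\pm\frac w\rho\cdot\frac{u-u_I}{\delta^a}+O(\delta^{a-h}+\delta^{b-h}).$$
By admissibility the error is a positive power of $\delta$. Let $\gamma_I$ be the image of $U_I$ under $u\mapsto(u-u_I)/\delta^a$. It follows that for some $\theta=\delta^{o(1)}$,
\begin{equation}\label{large}
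\sum_IU(I)\,\mathfrak m\{w\in\Sigma_I\}\geq\theta,\qquad\text{where }\ \Sigma_I=\{w\in[-1,1]:|\widehat{\gamma_I}(w/\rho)|\geq\theta\}.
\end{equation}

By \eqref{profile}, $\gamma_I$ gives mass at most $\rho^{\sigma-o(1)}$ to intervals of length $\rho$. So \eqref{ball} gives
$$\int_{|\xi|\leq2/\rho}|\widehat{\gamma_I}(\xi)|^2\,d\xi\leq\rho^{\sigma-1-o(1)}.$$
Since $\widehat{\gamma_I}$ is $1$-Lipschitz, we obtain
\begin{equation}\label{spectrum}
|\Sigma_I|_\rho\leq\rho^{\sigma-1-o(1)}.
\end{equation}

\smallskip
\emph{Step 3: the choice of scales.} Fix $I$ and $v\in J$. By \eqref{profile}, the set of $v'$ for which $w$ lies in a given interval of length $\rho$ has $V_J$-mass at most $\rho^{\sigma'-o(1)}$. Comparing with \eqref{large} and \eqref{spectrum}, we get $\sigma+\sigma'\leq1$ for every admissible triple.

Consider the continuous function $\Phi(j)=G(j)-F(1-j)-j$. For admissible triples,
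$$\Phi(b+h)-\Phi(b)=h(\sigma+\sigma'-1)\leq0,$$
so $\Phi$ is nonincreasing on $[0,1]$. But $\Phi(0)=-F(1)\leq-\frac12$ and $\Phi(1)=G(1)-1\geq-\frac12$. Hence $\Phi$ is constant. Therefore $G(1)=\frac12$, and
\begin{equation}\label{dual}
\sigma+\sigma'=1\qquad\text{for every admissible triple.}
\end{equation}

The function $\psi(j)=G(j)-j/2$ is nonnegative and vanishes at $0$ and $1$. So it attains its maximum at some $j_0\in(0,1)$. Fix $0<\eta<\frac13\min(j_0,1-j_0)$.

If $\psi$ is constant on $[j_0-\eta,j_0]$ or on $[j_0,j_0+\eta]$, let $[b,b+h]$ be that interval. Otherwise choose $c<\psi(j_0)$ larger than the minimum of $\psi$ on each of the two intervals, and let $(b,b+h)$ be the component of $\{\psi>c\}$ containing $j_0$. In both cases the triple $(1-b-h,b,h)$ is admissible, and
\begin{equation}\label{super}
G(b+j)-G(b)\geq j/2\quad\text{for }0\leq j\leq h,\qquad\text{with equality at }j=h.
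\end{equation}
We use this triple from now on. By \eqref{dual}, $\sigma=\sigma'=\frac12$.

\smallskip
\emph{Step 4: the contradiction.} By \eqref{profile} and \eqref{super}, for fixed $v$ the variable $y$ falls in a given interval of length $r\geq\rho$ with $V_J$-mass at most $\rho^{-o(1)}r^{1/2}$. This has two consequences.

First, together with \eqref{frost}, it shows that the distribution of $(v,y)$ under $\mathfrak m$ gives mass at most $\rho^{-o(1)}r$ to balls of radius $r\geq\rho$. Second, we may discard the pairs with $|y|\leq r_0$, for a suitable $r_0=\rho^{o(1)}$, and lose at most $\theta/2$ in \eqref{large}. After pigeonholing the sign and the dyadic size of $y$, we may assume that
$$y=y_0\tilde y,\qquad\tilde y\in[1,2],$$
where $y_0$ is fixed and $|y_0|=\rho^{o(1)}$. The left side of \eqref{large} is then still at least $\rho^{o(1)}$.

Now make the bi-Lipschitz change of variables
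$$z=(z_1,z_2)=\big(\tilde y^{-1/2},\,-v\,\tilde y^{-1/2}\big).$$
It makes the dependence on $u_I$ linear:
$$(w/y_0)^{-1/2}=u_Iz_1+z_2.$$
Let $\pi$ be the distribution of $z$, so that $\pi(B(z,r))\leq\rho^{-o(1)}r$ for $r\geq\rho$. By \eqref{large} and \eqref{spectrum}, there are bounded sets $\Sigma_I'\subset\R$ with
$$|\Sigma_I'|_\rho\leq\rho^{-\frac12-o(1)},\qquad\sum_IU(I)\,\pi\{z:u_Iz_1+z_2\in\Sigma_I'\}\geq\rho^{o(1)}.$$

Let $N$ be the number of intervals $K\in\cD_h$ meeting $X$. Each has mass $\rho^{o(1)}/N$, and each $I$ lies in one of them because $a>h$. In each $K$ choose the interval $I$ for which $\pi\{z:u_Iz_1+z_2\in\Sigma_I'\}$ is largest, and write $u_K$ and $\Sigma_K'$ for its data. Then
\begin{equation}\label{inc}
\frac1N\sum_K\pi\{z:u_Kz_1+z_2\in\Sigma_K'\}\geq\rho^{o(1)}.
\end{equation}
By \eqref{frost}, the numbers $u_K$ form a $(\rho,\frac12,\rho^{-o(1)})$-set. So does any subset of them of size $\rho^{o(1)}N$.

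Let $\mathcal L$ be the family of all lines $\{u_Kz_1+z_2=c\}$ with $c\in\Sigma_K'$. On one hand,
$$|\mathcal L|_\rho\leq\rho^{-\frac12-o(1)}N.$$
On the other hand, by \eqref{inc} there is a set of points $z$, of $\pi$-measure at least $\rho^{o(1)}$, each of which lies on lines of $\mathcal L$ for at least $\rho^{o(1)}N$ different $K$. Pigeonhole the $\rho$-squares according to the mass of this set that they carry, and keep one point in each selected square. This gives a $(\rho,1,\rho^{-o(1)})$-set $P$ of such points. Keep the same number $\rho^{o(1)}N$ of lines through each of them. Theorem \ref{RW} now gives
$$|\mathcal L|_\rho\geq\rho^{-\frac34+o(1)}N,$$
a contradiction. \qed

\subsection{Proof of Theorem \ref{even}(ii) in the plane}
Let $\kappa=\min(\kappa_0/2,1/4)$. Take $s$-Frostman probability measures $\mu$ on $E$ and $\mu'$ on $F$, with $s>\frac32-\kappa$. Since $s>1$, there are points $x_0,y_0$ in their supports with $x_0\cdot y_0\neq0$.

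For $T\in GL_2(\R)$ and $c\neq0$, replacing $(x,y)$ by $(Tx,c\,(T^t)^{-1}y)$ only rescales the dot products. So we may assume that $x_0=(1,\frac52)$ and $y_0=(-\frac12,1)$. Restrict the measures to small neighborhoods of these points, normalize them, and write
$$x=e^p(1,u),\qquad y=e^q(-v,1),\qquad\log(x\cdot y)=p+q+\log(u-v).$$
Let $\nu$ be the distribution of $\log(x\cdot y)$, and let $U$ and $V$ be the distributions of $u$ and $v$. Then $U$ and $V$ are $(s-1)$-Frostman, so they satisfy the hypothesis of Theorem \ref{osc} for large $|\lambda|$.

The projections of $e^{-i\lambda p}\mu$ and $e^{-i\lambda q}\mu'$ to the $u$ and $v$ axes have the form $fU$ and $gV$, with $|f|,|g|\leq1$. So Theorem \ref{osc} gives $|\widehat\nu(\lambda)|\leq|\lambda|^{-\kappa_0}$ for large $|\lambda|$. Combining this with Lemma \ref{L1},
$$\int_{R\leq|\lambda|\leq2R}|\widehat\nu(\lambda)|^2\,d\lambda\lesssim R^{-\kappa_0}R^{\frac32-s}\leq R^{-\kappa_0/2}.$$
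Summing over dyadic $R$ shows that $\nu$ has an $L^2$ density. Hence $|E\cdot F|>0$.

\subsection{Proof of Theorem \ref{even}(ii) in higher dimensions}
Let $d\geq4$ be even, and assume the result in $\R^{d-2}$. Put $a=\frac{d+1}{2}-\kappa$, so that $2<a<d-1$. Suppose that $\dH(E),\dH(F)>a$.

By the Marstrand--Mattila projection theorem \cite{Mat95}, $\dH(P_HF)=\min(\dH(F),d-1)$ for almost every hyperplane $H$ through the origin. Together with Lemma \ref{slice}, this gives one such $H$ with
$$\dH(E\cap H)>a-1,\qquad\dH(P_HF)>a.$$
Repeat the argument inside $H$, with the roles of the two sets exchanged. Since $a>2$ and $a-1<d-2$, we obtain a subspace $H'\subset H$ of dimension $d-2$ such that the compact sets
$$E'=P_{H'}(E\cap H),\qquad F'=(P_HF)\cap H'$$
both have dimension greater than $a-1=\frac{(d-2)+1}{2}-\kappa$.

If $x\in E\cap H$, $y\in F$ and $P_Hy\in H'$, then
$$x\cdot y=x\cdot P_Hy=P_{H'}x\cdot P_Hy.$$
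So $E'\cdot F'\subset E\cdot F$, and the induction hypothesis gives $|E\cdot F|>0$. \qed

\end{document}
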